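\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\begin{document}
\title{Unbalanced convolutions in large residue classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fouvry and Radziwi\l\l\ proved that a divisor-bounded sequence, once convolved with a
very short Siegel--Walfisz sequence, is equidistributed in the class $a \bmod q$ on
average over $q\le x^{17/33-\eps}$, provided that $0<|a|\le x/12$. We cross the
square-root barrier for residues of any polynomial size. For $0<|a|\le x^A$ we obtain the
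level $x^{1/2+\delta}$ with $\delta=10^{-7}A^{-2}$. No factorization of the moduli is
required, and the residue may be chosen separately for each modulus from any prescribed
set of $x^\delta$ such integers. There are consequences for the M\"obius function and the
divisor functions. The main ingredient is a bound for bilinear forms in Kloosterman
fractions with a rapidly oscillating archimedean factor. A Kakeya construction shows that
our estimate is false for moduli of size $x^{1-c/\log\log x}$.
\end{abstract}
\maketitle

\section{Introduction}

For a finitely supported arithmetic function $f$ and $(a,q)=1$, put
\[
E(f;q,a)=\sum_{n\equiv a\md q}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n).
\]
A central goal of the subject is to prove, for some $\delta>0$ and every $B$, that
\begin{equation}\label{goal}
\sum_{q\le x^{1/2+\delta}}\ \max_{(a,q)=1}|E(f;q,a)|\ll x(\log x)^{-B}
\end{equation}
when $f$ is the indicator function of the primes up to $x$, or a convolution
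$\alpha*\beta$ supported on integers of size $x$. For $\delta<0$ this is the
Bombieri--Vinogradov theorem.

Results with $\delta>0$ are of two kinds. Those of Zhang \cite{Zh}, Polymath \cite{Po}
and Maynard \cite{Ma3} allow large residues but ask that the moduli factor conveniently.
Those in the tradition of Bombieri, Fouvry, Friedlander and Iwaniec (see \cite{BFI,Ma1})
can sometimes handle all moduli, but they replace the maximum by one integer $a$ of
limited size. One then speaks of a level of distribution \emph{in a weak sense}. For prime
moduli the Chinese remainder theorem shows that taking the maximum is the same as letting
this one integer be arbitrarily large. The admissible size of $a$ therefore measures how
far a result in the weak sense is from \eqref{goal}.

We write $n\sim N$ for $N<n\le 2N$, and $\tau_k$ for the $k$th divisor function, with
$\tau=\tau_2$.

\begin{definition}
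A sequence $\beta$ supported on $n\sim N$ is \emph{Siegel--Walfisz} if, for some fixed
$k$ and every $B$,
\[
E(\beta\mathbf 1_{(\cdot,r)=1};q,b)\ll_B \tau(r)^k N(\log 2N)^{-B}
\]
uniformly for $q,r\ge1$ and $(b,q)=1$.
\end{definition}

Building on Green \cite{Gr} and Granville--Shao \cite{GS}, Fouvry and Radziwi\l\l\
\cite{FR} considered $\alpha*\beta$ with $\alpha$ arbitrary and $\beta$ Siegel--Walfisz
of length as small as $\exp((\log x)^\eps)$. They obtained the level $x^{17/33-\eps}$ for
$0<|a|\le x/12$. Wright \cite{Wr} improved the dependence on the length of $\beta$. The
exponent was raised to $14/27$ for small $a$ by Dong, Robles and Zeindler \cite{DRZ}, and
to $207/389$ for $|a|\le x^{175/389}$ by Pascadi \cite{Pa}. The exponential sum bounds
behind these results deteriorate by a power of $|a|$ when $a$ is large. We know of no
earlier estimate for these convolutions which passes $x^{1/2}$ by a power, for all moduli,
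when $a$ is of size $x^{100}$, say. Our first result provides one.

\begin{corollary}\label{cor:main}
Fix integers $k,A\ge1$ and $\eps>0$, and put $\delta=10^{-7}A^{-2}$. Let $x=MN$ with
$\exp((\log x)^\eps)\le N\le x^\delta$. Let $\alpha$ and $\beta$ be supported on
$m\sim M$ and $n\sim N$ and bounded by $\tau_k$, and suppose that $\beta$ is
Siegel--Walfisz. Let $\cA$ be a set of integers with
\begin{equation}\label{setA}
\#\cA\le x^\delta,\qquad 0<|a|\le x^A\quad(a\in\cA).
\end{equation}
Then for every $B$,
\[
\sum_{q\le x^{1/2+\delta}}\ \max_{\substack{a\in\cA\\(a,q)=1}}|E(\alpha*\beta;q,a)|
\ll x(\log x)^{-B}.
\]
\end{corollary}

An empty maximum is read as $0$. As in \cite{Gr,GS,FR}, a result on multiplicative
functions follows by extracting a small prime factor.

\begin{corollary}\label{cor:mult}
Let $k,A,\eps,\delta$ be as above and let $\cA$ satisfy \eqref{setA}. Let $f$ be
multiplicative with $|f|\le\tau_k$. Suppose that
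$E(f\mathbf 1_{\mathrm{primes}\,\le y};q,b)\ll_B y(\log y)^{-B}$ for every $B$,
uniformly for $y\ge2$ and $(b,q)=1$. Then for every $B$ and $1\le Q\le x^{1/2+\delta}$,
\[
\max_{\substack{a\in\cA\\(a,q)=1}}|E(f\mathbf 1_{(x,2x]};q,a)|
\ll\frac{x}{\varphi(q)(\log x)^{1-\eps}}
\]
for all but $O(Q(\log x)^{-B})$ moduli $q\sim Q$.
\end{corollary}

This applies to $\mu$ and to every $\tau_k$. The exceptional set is small enough for the
conclusion to hold for almost all \emph{prime} moduli.

These results fall short of \eqref{goal}. They say nothing about the primes, and since
$\delta\to0$ as $A\to\infty$ they do not give the maximum over all classes. For a single
residue $|a|\le x/12$ the exponents quoted above are much better than ours. What is gained
is the range of the residue.

Some restriction on the level is needed in Corollary \ref{cor:main}, even for small
residues.

\begin{theorem}\label{thm:kak}
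Fix $0<\delta\le1/10$. Let $x$ be large, $T=x^{\delta/(10\log\log x)}$ and $Q=x/T$. Let
$N\le T/2$ be a positive integer, $M=x/N$ and $\beta=\mathbf 1_{(N,2N]}$. There is a
sequence $\alpha$ supported on $m\sim M$, with values in $\{0,1\}$, such that for every
prime $q\sim Q$,
\[
\max_{1\le a\le x^\delta}E(\alpha*\beta;q,a)\ge \frac{x}{5Q}.
\]
\end{theorem}

\subsection{Precise statement of the main theorem}

Put $\cL=\log 2x$ and
\[
\Delta(Q)=\sum_{q\sim Q}\ \max_{\substack{a\in\cA\\(a,q)=1}}|E(\alpha*\beta;q,a)|,
\qquad
\mathcal E(Q)=\sum_{q\sim Q}\sum_{g\mid q}\ \sideset{}{^*}\sum_{b\bmod g}
|E(\beta\mathbf 1_{(\cdot,q)=1};g,b)|^2,
\]
where the star restricts the sum to reduced classes.

\begin{theorem}\label{thm:main}
Fix integers $k,A\ge1$ and put $\delta=10^{-7}A^{-2}$. Let $x=MN$ with
$1\le N\le x^\delta$, let $1\le Q\le x^{1/2+\delta}$, and let $\cA$ satisfy \eqref{setA}.
Let $\alpha$ and $\beta$ be supported on $m\sim M$ and $n\sim N$ and bounded by $\tau_k$.
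Then, with $C=C(k,A)$,
\[
\Delta(Q)^2\ll_{k,A}\cL^{C}\bigl(M^2Q^{-1}\mathcal E(Q)+x^2N^{-1/2}\bigr).
\]
\end{theorem}

The dispersion method reduces this to a bilinear estimate. The following definition
absorbs the congruence conditions that arise on the way.

\begin{definition}\label{def:ker}
Let $P\ge1$ be an integer, $\kappa\in P^{-1}\Z$ and $\xi\in\mathbb R$. A function $K$ on
$(0,\infty)^2$ is a \emph{kernel of type $(P,\kappa,\xi)$} if it vanishes outside the
pairs of coprime integers, and if there is $\phi:\SL_2(\Z/P\Z)\to\mathbb C$ with
$|\phi|\le1$ such that
\[
K(m,n)=\phi(\gamma)\,e\Bigl(\frac{\kappa u}{m}+\frac{\xi}{mn}\Bigr)
\]
for every $\gamma=\left(\begin{smallmatrix}u&v\\m&n\end{smallmatrix}\right)\in\SL_2(\Z)$
with $m,n>0$.
\end{definition}

The basic example, with $P=1$, is $e(\kappa\overline n/m+\xi/(mn))$.

\begin{theorem}\label{thm:bil}
Fix an integer $A\ge1$ and put $\eta=1/(5000A^2)$. Let $K$ be a kernel of type
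$(P,\kappa,\xi)$ with $P\le Y^\eta$, $0<|\kappa|\le Y^A$ and $|\xi|\le Y^A$. If
$|\alpha_m|,|\beta_n|\le1$, then
\[
\sum_{m\sim Y}\sum_{n\sim Y}\alpha_m\beta_nK(m,n)\ll_A Y^{2-\eta}.
\]
\end{theorem}

For comparison, take $P=1$ and $\xi=0$. The bound of Bettin and Chandee \cite{BC}, which
refines that of Duke, Friedlander and Iwaniec \cite{DFI}, is
$(1+|\kappa|/Y^2)^{1/2}Y^{2-1/20+\eps}$. It is trivial once $|\kappa|\ge Y^{21/10}$.

The difficulty comes from reciprocity. Each use of it produces a real phase of size about
$|\kappa|/Y^2$, and removing this by partial summation is too costly. We keep all these
phases. After amplification and two applications of Cauchy's inequality, we are left with
one Kloosterman fraction multiplied by $e(F)$, where $F$ is a rational function of
polynomial size. On short intervals $F$ is close to a polynomial of degree $O(A)$.
Vinogradov's mean value theorem lets us take the supremum over all such polynomials while
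retaining a saving from Weil's bound.

The tools are borrowed. The dispersion in \S\S\ref{sec:prep}--\ref{sec:W} follows
\cite{FR}. The amplification is that of \cite{DFI,BC}, arranged by residue classes as in
\cite{Pa,Ma1}. Combining Vinogradov's mean value theorem with Weil's bound in this way is
an idea of Heath-Brown and Pierce \cite{HBP}, who applied it to mixed character sums.
Theorem \ref{thm:kak} rests on the Kakeya set of Green and Ruzsa \cite{GR}.

\section{Conventions and lemmas}

\subsection{Conventions}

We write $e(t)=\exp(2\pi it)$, and a bar over an integer denotes its inverse modulo the
relevant denominator or modulus. In \S\S2--\ref{sec:bil} the letter $\eps$ is an
arbitrarily small positive number and $C$ depends only on $k$ and $A$. Both may change
from line to line. Implied constants may depend on $k,A,B,\eps$ and on the Siegel--Walfisz
constants. We may assume that $x$ and $Y$ are large.

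Fix a smooth $\psi$ with $\mathbf 1_{[1,2]}\le\psi\le\mathbf 1_{[1/2,5/2]}$, and put
$\widehat\psi(\theta)=\int\psi(y)e(-\theta y)\,dy$. Poisson summation gives
\begin{equation}\label{poisson}
\sum_{m\equiv b\md\ell}\psi\Bigl(\frac mM\Bigr)
=\frac M\ell\sum_{h\in\Z}\widehat\psi\Bigl(\frac{hM}\ell\Bigr)e\Bigl(\frac{hb}\ell\Bigr).
\end{equation}
Since $\psi$ has bounded variation, we also have, uniformly in $b$, $\ell$ and $M$,
\begin{equation}\label{crude}
\sum_{m\equiv b\md\ell}\psi\Bigl(\frac mM\Bigr)=\widehat\psi(0)\frac M\ell+O(1).
\end{equation}

\subsection{Lemmas}

We quote four known results.

\begin{lemma}[Landreau \cite{La}]\label{lem:lan}
For each integer $J\ge2$ we have
$\tau(n)\ll_J\sum_{d\mid n,\ d\le n^{1/J}}\tau(d)^J$.
\end{lemma}

\begin{lemma}[Shiu \cite{Sh}]\label{lem:shiu}
Let $f$ be multiplicative with $0\le f\le\tau_k$. If $z^\eps\le y\le z$,
$q\le yz^{-\eps}$ and $(b,q)=1$, then
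\[
\sum_{\substack{z-y<n\le z\\ n\equiv b\md q}}f(n)
\ll\frac{y}{\varphi(q)\log z}\exp\Bigl(\sum_{p\le z}\frac{f(p)}p\Bigr).
\]
\end{lemma}

\begin{lemma}[Bourgain--Demeter--Guth \cite{BDG}, Wooley \cite{Wo}]\label{lem:vmvt}
Let $d\ge3$, $D=d(d+1)/2$ and $r\ge D$ be integers. The system
\begin{equation}\label{vin}
s_1^i+\dots+s_r^i=s_{r+1}^i+\dots+s_{2r}^i\qquad(1\le i\le d)
\end{equation}
has $O_{d,r,\eps}(S^{2r-D+\eps})$ solutions in integers $1\le s_1,\dots,s_{2r}\le S$.
\end{lemma}

\begin{lemma}[Weil; see \cite{Bo}]\label{lem:weil}
Let $p$ be prime, let $s_1,\dots,s_J\in\mathbb F_p$ be distinct, and let
$b_1,\dots,b_J\in\mathbb F_p$ be not all zero. Then
\[
\sum_{\substack{y\in\mathbb F_p\\ y\ne-s_1,\dots,-s_J}}
e\Bigl(\frac1p\sum_{i\le J}b_i\overline{(y+s_i)}\Bigr)\ll_J\sqrt p.
\]
\end{lemma}

The last two lemmas give the estimate that copes with the archimedean phase.

\begin{lemma}\label{lem:mixed}
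Let $A\ge1$ be an integer and $\sigma=1/(40A^2)$. Let $R\ge1$ and $\Theta\ne0$ be
integers with $R|\Theta|\le Y^{A+1}$. For each $c$ in a set $\mathcal C$ of positive
integers not exceeding $2Y$, suppose given
\begin{enumerate}
\item integers $u_c,w_c$ with $u_cw_c\equiv1\md c$;
\item a real interval $I_c$ containing at most $c$ integers;
\item a function $F_c$ which is holomorphic and $O(Y^A)$ within distance $Y^{3/4}$ of
$I_c$, and real at real points.
\end{enumerate}
Put $\chi_c(t)=e\bigl(\Theta u_ct\,\overline{(w_c+Rt)}/c\bigr)$ if $(w_c+Rt,c)=1$, and
$\chi_c(t)=0$ otherwise. Then
\[
\sum_{c\in\mathcal C}\Bigl|\sum_{t\in I_c}\chi_c(t)e(F_c(t))\Bigr|\ll Y^{2-\sigma}.
\]
\end{lemma}

\begin{proof}
Let $S=\lfloor Y^{1/4}\rfloor$, $d=2A+1$, $D=d(d+1)/2$ and $r=D+2$, so that $r\le8A^2$.
Replacing $t$ by $t+s$ and averaging over $1\le s\le S$ changes each inner sum by $O(S)$.
By Cauchy's estimates, $F_c(t+s)$ differs from its Taylor polynomial of degree $d$ in $s$
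by $O(Y^{A-(d+1)/2})=O(Y^{-1})$. The sum in the lemma is therefore at most
\begin{equation}\label{slide}
\frac1S\sum_{c\in\mathcal C}\ \sum_{t\bmod c}M_c(t)+O(Y^{5/4}),
\end{equation}
where
\[
M_c(t)=\max_{\theta\in\mathbb R^d}
\Bigl|\sum_{s\le S}\chi_c(t+s)e(\theta_1s+\dots+\theta_ds^d)\Bigr|.
\]
Raise the sum over $s$ to the power $r$ and group the terms according to the first $d$
power sums of $s_1,\dots,s_r$. There are $O(S^D)$ groups, and within each group the phase
involving $\theta$ is constant. Cauchy's inequality gives
\[
\sum_{t\bmod c}M_c(t)^{2r}\ll S^D\sum_{\mathbf s}|\mathfrak S_c(\mathbf s)|,\qquad
\mathfrak S_c(\mathbf s)=\sum_{t\bmod c}\ \prod_{i\le r}
\chi_c(t+s_i)\overline{\chi_c(t+s_{r+i})},
\]
where $\mathbf s$ runs over the solutions of \eqref{vin}.

For $O(S^r)$ solutions the second half of $\mathbf s$ is a permutation of the first. For
these we use $|\mathfrak S_c(\mathbf s)|\le c$. For any other solution, some value $s_*$
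occurs a different number of times in the two halves. Put
\[
Z=r!\,R|\Theta|\prod_{s_i\ne s_*}|s_i-s_*|.
\]
This is a positive integer, bounded by a fixed power of $Y$ and independent of $c$.

By the Chinese remainder theorem, $\mathfrak S_c(\mathbf s)$ is a product of local factors
over the prime powers exactly dividing $c$. Suppose that $p\,\|\,c$ and $p\nmid Z$. With
$y=t+w_c\overline R$ we have
\[
u_ct\,\overline{(w_c+Rt)}\equiv u_c\overline R-\overline R^{\,2}\,\overline y\md p .
\]
The local factor thus has phase
$b\sum_{i\le r}\bigl(\overline{(y+s_i)}-\overline{(y+s_{r+i})}\bigr)/p$ with $p\nmid b$.
Since $p\nmid Z$, the coefficient of $\overline{(y+s_*)}$ is nonzero modulo $p$. By Lemma
\ref{lem:weil} the factor is $O(\sqrt p)$. We bound all other factors trivially. Write
$c=c_1c_2$ with $c_1$ squarefree, $c_2$ squarefull and $(c_1,c_2)=1$. Then
\[
|\mathfrak S_c(\mathbf s)|\ll Y^{1/2+\eps}c_2^{1/2}(c_1,Z)^{1/2}.
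\]
We have $\sum_{c_1\le z}(c_1,Z)\le z\tau(Z)$ and $\sum_{c_2\le 2Y}c_2^{-1/2}\ll\log Y$.
Hence $\sum_c|\mathfrak S_c(\mathbf s)|\ll Y^{3/2+\eps}$, and Lemma \ref{lem:vmvt} yields
\[
\sum_{c\in\mathcal C}\sum_{t\bmod c}M_c(t)^{2r}
\ll S^D\bigl(S^rY^2+S^{2r-D}Y^{3/2+\eps}\bigr)\ll S^{2r}Y^{3/2+\eps}.
\]
By H\"older's inequality, \eqref{slide} is $O(Y^{2-1/(4r)+\eps})$. Since $4r\le32A^2$,
the lemma follows.
\end{proof}

\section{Preparation of the dispersion}\label{sec:prep}

In this section and the next two we deduce Theorem \ref{thm:main} from Theorem
\ref{thm:bil}. We omit from all sums those $q$ that are coprime to no element of $\cA$.
For each remaining $q\sim Q$, let $a_q\in\cA$ attain the maximum in $\Delta(Q)$, and choose
$c_q$ with $|c_q|=1$ and $c_qE(\alpha*\beta;q,a_q)\ge0$. Put
\[
\rho_q(m)=\sum_{mn\equiv a_q\md q}\beta_n,\qquad
\rho_q^0(m)=\frac1{\varphi(q)}\sum_{(mn,q)=1}\beta_n,
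\]
so that $\Delta(Q)=\sum_m\alpha_m\sum_qc_q(\rho_q(m)-\rho_q^0(m))$.

Since $a_q$ may be of size $x$, the equality $mn=a_q$ can occur. Let $\rho_q^\flat(m)$ be
$\rho_q(m)$ with the additional condition $mn\ne a_q$. The omitted terms contribute
$O(Qx^\eps)$ to $\Delta(Q)$. By Cauchy's inequality,
\begin{equation}\label{cauchy}
\Delta(Q)^2\ll M\cL^C\,(W-2\operatorname{Re}V+U)+Q^2x^\eps,
\end{equation}
where
\begin{align*}
U&=\sum_{q_1,q_2}c_{q_1}\overline{c_{q_2}}\sum_m\psi\Bigl(\frac mM\Bigr)
\rho^0_{q_1}(m)\overline{\rho^0_{q_2}(m)},\\
V&=\sum_{q_1,q_2}c_{q_1}\overline{c_{q_2}}\sum_m\psi\Bigl(\frac mM\Bigr)
\rho^\flat_{q_1}(m)\overline{\rho^0_{q_2}(m)},\\
W&=\sum_{q_1,q_2}c_{q_1}\overline{c_{q_2}}\sum_m\psi\Bigl(\frac mM\Bigr)
\rho^\flat_{q_1}(m)\overline{\rho^\flat_{q_2}(m)}.
\end{align*}
Write $\langle f\rangle$ for the mean value of a periodic function $f$ on $\Z$. We define
$U^\MT$, $V^\MT$ and $W^\MT$ by replacing $\rho^\flat$ with $\rho$, and then each sum
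$\sum_m\psi(m/M)f(m)$ with $\widehat\psi(0)M\langle f\rangle$.

\section{Study of $U$ and $V$}

Open the sums over $n_1$ and $n_2$. In $U$ the only condition on $m$ is $(m,q_1q_2)=1$.
By M\"obius inversion and \eqref{crude}, the sum over $m$ differs from its main term by
$O(\tau(q_1q_2))$. In $V$ the variable $m$ lies in one class modulo $q_1$, is coprime to
$q_2$, and avoids at most one value. The error is then $O(\tau(q_2))$. Summing over the
other variables, we obtain
\begin{equation}\label{UV}
U=U^\MT+O(N^2\cL^C),\qquad V=V^\MT+O(N^2Q\cL^C).
\end{equation}

\section{Study of $W$}\label{sec:W}

Writing $a_i=a_{q_i}$, we have
\[
W=\sum_{q_1,q_2}c_{q_1}\overline{c_{q_2}}
\sum_{\substack{n_1,n_2\sim N\\(n_i,q_i)=1}}\beta_{n_1}\overline{\beta_{n_2}}
\sum_m\psi\Bigl(\frac mM\Bigr),
\]
where $m$ satisfies $mn_1\ne a_1$, $mn_2\ne a_2$ and
\begin{equation}\label{system}
mn_1\equiv a_1\md{q_1},\qquad mn_2\equiv a_2\md{q_2}.
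\end{equation}
Put $g=(q_1,q_2)$ and $\Lambda=a_1n_2-a_2n_1$. The system \eqref{system} has one solution
modulo $[q_1,q_2]$ if $g\mid\Lambda$, and none otherwise. Thus $W^\MT$ is obtained by
replacing the sum over $m$ with $\widehat\psi(0)M\mathbf 1_{g\mid\Lambda}/[q_1,q_2]$.

\subsection{The terms with $\Lambda=0$}\label{sec:diag}

Here $n_2$ is determined by $q_1$, $q_2$ and $n_1$. We use
$|\beta_{n_1}\beta_{n_2}|\ll N^{1/4}$. The contribution to $W^\MT$ is
\[
\ll MN^{5/4}\sum_{q_1,q_2\sim Q}\frac1{[q_1,q_2]}\ll MN^{5/4}\cL.
\]

In $W$, the identity $n_1(mn_2-a_2)=n_2(mn_1-a_1)$ shows that $q_2$ divides $mn_1-a_1$.
Write $mn_1-a_1=q_1r$. There are then at most $\tau(q_1)\tau(|r|)$ choices of $q_2$. For
fixed $q_1$ and $n_1$, the integer $r$ runs over $O(M/Q)$ consecutive terms of a
progression with difference $n_1$, and $0<|r|\le x^{A+1}$. Apply Lemma \ref{lem:lan} with
$J=4(A+1)$. Since $M/Q\ge x^{1/4}$,
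\[
\sum_r\tau(|r|)\ll\frac MQ\sum_{d\le x^{1/4}}\frac{\tau(d)^J(d,n_1)}d
\ll\frac MQN^{1/4}\cL^C.
\]
The terms with $\Lambda=0$ therefore contribute $O(MN^{3/2}\cL^C)$ to $W-W^\MT$.

\subsection{Controlling the common factor}

Now fix $a_1,a_2\in\cA$ and $n_1,n_2\sim N$ with $\Lambda\ne0$. Let $\mathcal R$ be the
corresponding part of $W-W^\MT$, without the factor $\beta_{n_1}\overline{\beta_{n_2}}$.
It is a sum over those $q_1,q_2$ for which $a_{q_i}=a_i$, $(n_i,q_i)=1$ and $g\mid\Lambda$.
We shall prove that
\begin{equation}\label{R}
\mathcal R\ll Mx^{-4\delta+\eps}.
\end{equation}

There are $O(x^\eps)$ divisors $g$ of $\Lambda$. Given $g$, there are $O(Q/g)$ choices of
$q_1$, then $O(M/Q)$ choices of $m$, and then $O(x^\eps)$ choices of $q_2$, because $q_2$
divides the nonzero integer $mn_2-a_2$. The corresponding main terms add up to $O(M/g)$.
So the terms with $g>x^{4\delta}$ are acceptable.

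In the remaining terms we drop the conditions $mn_i\ne a_i$. If $mn_1=a_1$, then
$mn_2\ne a_2$, since $\Lambda\ne0$. Hence this value of $m$ occurs for $O(Qx^\eps)$ pairs
$q_1,q_2$. The same holds with the indices exchanged, and this error is also acceptable.

\subsection{Solving the congruences}

Fix $g\mid\Lambda$ with $g\le x^{4\delta}$, and put $\lambda=\Lambda/g$ and $P=n_1n_2$.
Let $k_1,k_2$ be any coprime positive integers, put $q_i=gk_i$, and choose
$\gamma=\left(\begin{smallmatrix}u&v\\k_1&k_2\end{smallmatrix}\right)\in\SL_2(\Z)$.

If $m$ solves \eqref{system}, then the integers $y_1=n_2(mn_1-a_1)/q_1$ and
$y_2=n_1(mn_2-a_2)/q_2$ satisfy
\[
Pm=a_1n_2+gk_1y_1=a_2n_1+gk_2y_2.
\]
Thus $k_2y_2-k_1y_1=\lambda$, and there is a unique integer $t$ with
\[
y_2=\lambda u+tk_1,\qquad y_1=\lambda v+tk_2.
\]
Conversely, an integer $t$ comes from a solution $m$ exactly when
\[
n_2\mid y_1,\qquad n_1\mid y_2,\qquad P\mid a_2n_1+gk_2y_2.
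\]
These conditions define a set $\mathcal T(\gamma)$ of classes $t\bmod P$, which depends
only on $\gamma\bmod P$. The correspondence between $m$ and $t$ is
\begin{equation}\label{mt}
\frac m{gk_1k_2}=\frac tP+\frac{\lambda u}{Pk_1}+\frac{a_2}{gn_2k_1k_2}.
\end{equation}
In particular, $\mathcal T(\gamma)$ is in bijection with the solutions of \eqref{system}
modulo $gk_1k_2$.

For $h\in\Z$ and $y\in\mathbb R$, define
\[
K_{h,y}(k_1,k_2)=e\Bigl(\frac{h(m_0-My)}{gk_1k_2}\Bigr)
\]
if $(k_1,k_2)=1$ and \eqref{system} has exactly one solution $m_0$ modulo $gk_1k_2$. Set
$K_{h,y}=0$ elsewhere. By \eqref{mt} this is a kernel of type $(P,\kappa,\xi)$ with
\[
\kappa=\frac{h\lambda}P,\qquad \xi=\frac hg\Bigl(\frac{a_2}{n_2}-My\Bigr).
\]
Indeed, we may take $\phi(\gamma)=e(ht/P)$ if $\mathcal T(\gamma)=\{t\}$, and
$\phi(\gamma)=0$ otherwise.

\subsection{Expanding in Fourier series}

Apply \eqref{poisson} with $\ell=gk_1k_2\le4Q^2$. The term $h=0$ is the main term. Put
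\[
H=Q^2M^{-1}x^\delta\le x^{4\delta}.
\]
The terms with $|h|>H$ are negligible, by the rapid decay of $\widehat\psi$. If $H<1$
nothing remains. Otherwise $Q\ge x^{1/2-\delta}$, and so $Y:=Q/g\ge x^{1/3}$. On opening
$\widehat\psi$, the remaining terms become
\begin{equation}\label{four}
\frac M{gY^2}\sum_{1\le|h|\le H}\int\psi(y)
\sum_{k_1,k_2\sim Y}b_{k_1}b'_{k_2}K_{h,y}(k_1,k_2)\,dy.
\end{equation}
Here $b_{k_1}=c_{gk_1}Y/k_1$ if $a_{gk_1}=a_1$ and $(n_1,gk_1)=1$, and $b_{k_1}=0$
otherwise. The coefficient $b'_{k_2}$ is defined in the same way from
$\overline{c_{gk_2}}$, $a_2$ and $n_2$.

We have $\kappa\ne0$ and $|\kappa|,|\xi|\le x^{A+1}\le Y^{6A}$. We apply Theorem
\ref{thm:bil} with $6A$ in place of $A$, so that $\eta=1/(180000A^2)>54\delta$. Then
$Y^\eta\ge x^{18\delta}$, which exceeds $P\le4x^{2\delta}$. Hence \eqref{four} is
$O(MHY^{-\eta})=O(Mx^{-14\delta})$. Summing over $g$ proves \eqref{R}.

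We now sum \eqref{R} over $a_1,a_2,n_1,n_2$ and add the bound of \S\ref{sec:diag}. Since
$N\le x^\delta$, this gives
\begin{equation}\label{W}
W-W^\MT\ll MN^{3/2}\cL^C+MN^2x^{-2\delta+\eps}\ll MN^{3/2}\cL^C.
\end{equation}

\subsection{The main term}

Put $\nu_q=\rho_q-\rho^0_q$. Then
\[
W^\MT-2\operatorname{Re}V^\MT+U^\MT
=\widehat\psi(0)M\sum_{q_1,q_2}c_{q_1}\overline{c_{q_2}}\,
\langle\nu_{q_1}\overline{\nu_{q_2}}\rangle .
\]
Let $g\mid q$. The mean of $\nu_q$ on the class $b\bmod g$ is $0$ if $(b,g)>1$, and
otherwise it is $(g/q)E(\beta\mathbf 1_{(\cdot,q)=1};g,a_q\overline b)$. Take
$g=(q_1,q_2)$. Once $m\bmod g$ is given, the residues of $m$ modulo $q_1$ and modulo $q_2$
are independent. Therefore
\[
|\langle\nu_{q_1}\overline{\nu_{q_2}}\rangle|\le\frac g{2Q^2}\sum_{i=1}^2\
\sideset{}{^*}\sum_{b\bmod g}|E(\beta\mathbf 1_{(\cdot,q_i)=1};g,b)|^2 .
\]
Given $g$ and one of the moduli, there are at most $2Q/g$ choices of the other. The main
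term is thus $O(MQ^{-1}\mathcal E(Q))$. Together with \eqref{cauchy}, \eqref{UV} and
\eqref{W}, this proves Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:bil}}\label{sec:bil}

Let $\mathcal B$ be the sum in the theorem. Put $\sigma=1/(40A^2)$ and $L=Y^{\sigma/25}$,
so that $P\le L$. Let $\mathcal P$ be the set of primes $\ell\sim L$.

\subsection{Amplification}

We have
\[
\#\mathcal P\cdot\mathcal B=\sum_{m\sim Y}\alpha_m\sum_{b\bmod m}\
\sum_{\substack{\ell\in\mathcal P,\ n\sim Y\\ \ell n\equiv b\md m}}\beta_nK(m,n).
\]
Cauchy's inequality in $m$ and $b$ gives
\[
|\mathcal B|^2\ll\frac{Y^2(\log L)^2}{L^2}\sum_{\ell_1,\ell_2\in\mathcal P}\
\sum_{\substack{m,n_1,n_2\sim Y\\ \ell_1n_1\equiv\ell_2n_2\md m}}
\beta_{n_1}\overline{\beta_{n_2}}K(m,n_1)\overline{K(m,n_2)}.
\]
Given $\ell_1,\ell_2,m,n_1$, there are at most $(\ell_2,m)$ values of $n_2$. So for each
pair $\ell_1,\ell_2$,
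\begin{equation}\label{count}
\#\{m,n_1,n_2\sim Y:\ \ell_1n_1\equiv\ell_2n_2\md m\}\ll Y^2.
\end{equation}
Hence there are $O(LY^2)$ terms with $\ell_1=\ell_2$. There are also $O(LY^2)$ terms with
$\ell_1\ne\ell_2$ and $\ell_1n_1=\ell_2n_2$, since then $\ell_2\mid n_1$. In all other
terms, $\ell_1n_1-\ell_2n_2=jm$ with $0<|j|\le3L$.

Call $\mathbf l=(\ell_1,\ell_2,j)$ a \emph{label} if $\ell_1\neq\ell_2$ lie in
$\mathcal P$ and $0<|j|\le3L$. A second application of Cauchy's inequality, in $n_1$ and
$n_2$, gives
\begin{equation}\label{amp}
|\mathcal B|^2\ll\frac{Y^2(\log L)^2}{L^2}
\biggl(LY^2+Y\Bigl(\sum_{\mathbf l,\mathbf l'}|\mathcal S(\mathbf l,\mathbf l')|
\Bigr)^{1/2}\biggr).
\end{equation}
Here
\[
\mathcal S(\mathbf l,\mathbf l')=\sum_{\substack{n_1,n_2\sim Y\\ m,m'\in(Y,2Y]}}
K(m,n_1)\overline{K(m,n_2)}\,\overline{K(m',n_1)}K(m',n_2),
\]
with $m=(\ell_1n_1-\ell_2n_2)/j$ and $m'=(\ell_1'n_1-\ell_2'n_2)/j'$. Recall that $K$
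vanishes unless its arguments are integers. We shall show that
\begin{equation}\label{target}
\sum_{\mathbf l,\mathbf l'}|\mathcal S(\mathbf l,\mathbf l')|\ll L^3Y^2.
\end{equation}
Then \eqref{amp} gives $\mathcal B\ll Y^2L^{-1/4}\log L$. This proves the theorem, because
$L^{1/4}=Y^{1/(4000A^2)}$.

\subsection{The degenerate terms}

Put $\omega(\mathbf l)=j(\ell_1-\ell_2)/(\ell_1\ell_2)$. Since $0<|j|<\ell_1\ell_2$, at
least one of $\ell_1,\ell_2$ divides the reduced denominator of $\omega(\mathbf l)$. If
$\omega(\mathbf l')=\omega(\mathbf l)$, this prime is one of $\ell_1',\ell_2'$, and $j'$ is
determined by $\mathbf l$, $\ell_1'$ and $\ell_2'$. So for each $\mathbf l$ there are
$O(L)$ such labels $\mathbf l'$. By \eqref{count}, these pairs contribute $O(L^3Y^2)$ to
\eqref{target}.

There are $O(L^6)$ pairs of labels, and $O(Y^2L^{-3})$ pairs $n_1,n_2$ with
$\gcd(n_1,n_2)>L^3$. These terms also contribute $O(L^3Y^2)$.

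It remains to fix labels with $\omega(\mathbf l)\ne\omega(\mathbf l')$ and an integer
$d\le L^3$, and to show that the part $\mathcal S_d$ of $\mathcal S(\mathbf l,\mathbf l')$
with $\gcd(n_1,n_2)=d$ satisfies
\begin{equation}\label{Sd}
\mathcal S_d\ll L^{19}Y^{2-\sigma}.
\end{equation}
This suffices, since $L^9\cdot L^{19}Y^{2-\sigma}=L^3Y^2$.

\subsection{Transformation of the exponential sum}

The next lemma is a form of reciprocity which needs no coprimality hypotheses and keeps
the archimedean terms exactly.

\begin{lemma}\label{lem:trans}
Let $G=(G_{ij})\in\mathrm{GL}_2(\mathbb Q)$, and let $\nu\ge1$ be an integer such that
$\nu G$ and $\nu G^{-1}$ have integer entries. For each congruence class of $\SL_2(\Z)$
modulo $P\nu^2$ there is a constant $\zeta$, with $|\zeta|\le1$, having the following
property. If $\gamma=\left(\begin{smallmatrix}u&v\\c&w\end{smallmatrix}\right)$ lies in
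the class, $c\ne0$, and the row vector $(m,n)=(c,w)G$ has positive entries, then
\[
K(m,n)=\zeta\,e\Bigl(\frac\kappa{\det G}\Bigl(\frac uc-\frac{G_{21}}{cm}\Bigr)
+\frac\xi{mn}\Bigr).
\]
\end{lemma}

\begin{proof}
If $(c,w)G$ is never a primitive integer vector for $\gamma$ in the class, take $\zeta=0$.
Otherwise choose $\gamma_0$ in the class and $\gamma_0'\in\SL_2(\Z)$ such that $\gamma_0G$
and $\gamma_0'$ have the same bottom row. The matrix
$\Gamma=\gamma_0'G^{-1}\gamma_0^{-1}$ has bottom row $(0,1)$ and determinant $1/\det G$.
Thus
\[
\Gamma=\begin{pmatrix}1/\det G&b\\0&1\end{pmatrix}
\]
for some rational $b$, and $\nu\Gamma$ has integer entries.

For any $\gamma$ in the class, the matrix
$\gamma'=\Gamma\gamma G=\gamma_0'+\Gamma(\gamma-\gamma_0)G$ lies in $\SL_2(\Z)$ and is
congruent to $\gamma_0'$ modulo $P$. Its bottom row is $(m,n)$. Using $uw-vc=1$, we find
that its top left entry $u'$ satisfies
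\[
\frac{u'}m=b+\frac1{\det G}\cdot\frac{uG_{11}+vG_{21}}{cG_{11}+wG_{21}}
=b+\frac1{\det G}\Bigl(\frac uc-\frac{G_{21}}{cm}\Bigr).
\]
Definition \ref{def:ker} now gives the claim with $\zeta=\phi(\gamma_0')e(\kappa b)$.
\end{proof}

In $\mathcal S_d$ write $n_1=dc$ and $n_2=dw$ with $c,w$ coprime. As row vectors,
$(m,n_i)=(c,w)G_i$, where
\[
G_1=\frac dj\begin{pmatrix}\ell_1&j\\-\ell_2&0\end{pmatrix},\qquad
G_2=\frac dj\begin{pmatrix}\ell_1&0\\-\ell_2&j\end{pmatrix}.
\]
We have $\det G_1=d^2\ell_2/j$ and $\det G_2=d^2\ell_1/j$, and the matrices
$d\ell_2G_1^{-1}$ and $d\ell_1G_2^{-1}$ have integer entries. The same applies to $m'$. So
$\nu=d|jj'|\ell_1\ell_2\ell_1'\ell_2'\ll L^9$ is admissible for all four matrices. Put
$R=P\nu^2\ll L^{19}$.

When $\gamma=\left(\begin{smallmatrix}u&v\\c&w\end{smallmatrix}\right)$ stays in one class
modulo $R$, Lemma \ref{lem:trans} gives
\begin{align*}
K(m,n_1)&=\zeta_1\,e\Bigl(\frac{\kappa j}{d^2\ell_2}\cdot\frac uc
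+\frac{\kappa+\xi}{mn_1}\Bigr),\\
K(m,n_2)&=\zeta_2\,e\Bigl(\frac{\kappa j}{d^2\ell_1}\cdot\frac uc
+\frac{\kappa\ell_2}{\ell_1mn_1}+\frac\xi{mn_2}\Bigr),
\end{align*}
and similar formulas for $m'$. The summand in $\mathcal S_d$ is therefore
\begin{equation}\label{summand}
\zeta\,e\Bigl(\frac{\Omega u}c+F\Bigr),\qquad
\Omega=\frac\kappa{d^2}\bigl(\omega(\mathbf l)-\omega(\mathbf l')\bigr).
\end{equation}
Here $|\zeta|\le1$ depends only on the class. The function $F$ is a linear combination of
the four quantities $1/(mn_i)$ and $1/(m'n_i)$, with real coefficients that are $O(Y^A)$
and independent of $c$ and $w$. The number $\Theta=-\Omega R$ is a nonzero integer, and
$R|\Theta|\le Y^{A+1}$.

\subsection{Conclusion}

Split the sum according to the class of $w$ modulo $R$, and fix one of these $R$ classes.
For each $c\sim Y/d$, choose $w_c$ in this class and coprime to $c$, discarding $c$ if
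there is none. Complete it to
$\gamma_c=\left(\begin{smallmatrix}u_c&v_c\\c&w_c\end{smallmatrix}\right)\in\SL_2(\Z)$.

Suppose that $w=w_c+Rt$ is coprime to $c$, and choose an integer $z$ with
$zw\equiv-u_ct\md c$. The matrix
\[
\gamma=\begin{pmatrix}u_c+Rz&\ v_c+R(u_ct+zw)/c\\ c&w\end{pmatrix}
\]
lies in $\SL_2(\Z)$ and is congruent to $\gamma_c$ modulo $R$. For this matrix,
\[
e\Bigl(\frac{\Omega u}c\Bigr)
=e\Bigl(\frac{\Omega u_c}c\Bigr)
e\Bigl(\frac{\Theta u_ct\,\overline{(w_c+Rt)}}c\Bigr).
\]
So for fixed $c$, the summand \eqref{summand} is a constant of modulus at most $1$ times
$\chi_c(t)e(F_c(t))$. Here $\chi_c$ is as in Lemma \ref{lem:mixed}, and $F_c(t)$ is $F$
viewed as a function of $t$.

The quantities $n_2,m,m'$ are linear in $t$, with slopes $O(LdR)=O(L^{23})$. The
conditions $n_2,m,m'\in(Y,2Y]$ define an interval $I_c$, which contains at most
$Y/(dR)+1\le c$ integers. At complex points within distance $Y^{3/4}$ of $I_c$, all three
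quantities have modulus at least $Y/2$. Hence $F_c$ is holomorphic and $O(Y^A)$ there.

Lemma \ref{lem:mixed} now bounds the contribution of our class by $O(Y^{2-\sigma})$.
Summing over the $R$ classes gives \eqref{Sd}. This proves Theorem \ref{thm:bil}.

\section{Proof of Corollary \ref{cor:main}}

By Theorem \ref{thm:main} and a dyadic decomposition, it is enough to show that
$\mathcal E(Q)\ll QN^2\cL^{-B}$ for every $B$. Let $B_1$ be large.

A variance is at most the corresponding second moment. So, by Cauchy's inequality,
\[
\sideset{}{^*}\sum_{b\bmod g}|E(\beta\mathbf 1_{(\cdot,q)=1};g,b)|^2
\le\Bigl(\frac Ng+1\Bigr)\sum_n|\beta_n|^2.
\]
Each $g$ divides at most $2Q/g$ moduli $q\sim Q$. The terms with $g>\cL^{B_1}$ therefore
contribute $O(QN^2\cL^C(\cL^{-B_1}+N^{-1}))$.

By the Siegel--Walfisz condition, the terms with $g\le\cL^{B_1}$ contribute
$O(QN^2\cL^{C+2B_1}(\log N)^{-B_2})$ for every $B_2$. Since $\log N\ge(\log x)^\eps$, it
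suffices to take first $B_1$ and then $B_2$ large.

\section{Proof of Corollary \ref{cor:mult}}

We follow the argument of \cite{FR}, and may assume that $\eps<1$. Put
$y=\exp((\log x)^{\eps/k})$, $\theta=\cL^{-k-1}$ and $y_i=y(1+\theta)^i$. Let $i_0$ be
the least index with $y_{i_0}\ge x^\delta$, so that $i_0\ll\cL/\theta$.

For $0\le i<i_0$, let $\beta^{(i)}$ be the restriction of $f$ to the primes in
$(y_i,y_{i+1}]$. Let $\alpha^{(i)}$ be the restriction of $f$ to the integers
$m\sim x/y_i$ with no prime factor in $(y,y_{i+1}]$. Write
\[
f\mathbf 1_{(x,2x]}=\sum_{i<i_0}\alpha^{(i)}*\beta^{(i)}+f_0 .
\]
An integer $n$ has at most one representation $n=mp$ in the sum over $i$, because $p$
must be the least prime factor of $n$ exceeding $y$. Such a representation has weight
$f(m)f(p)=f(n)$. Thus $|f_0|\le\tau_k$, and $f_0$ is supported on the union of three sets:
\begin{enumerate}
\item the $n\sim x$ with no prime factor in $(y,x^\delta]$;
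\item the $n\sim x$ divisible by $pp'$, where $p$ and $p'$ are primes, possibly equal, in
the same interval $(y_i,y_{i+1}]$ with $i<i_0$;
\item the $n$ in $(x,(1+\theta)x]$ or in $(2x,2(1+\theta)x]$.
\end{enumerate}
Note that $\sum_{y_i<p\le y_{i+1}}1/p\ll\theta$. By Lemma \ref{lem:shiu}, in any reduced
class modulo $q$ the sums of $\tau_k$ over these three sets are respectively
\[
\ll\frac{x(\log y)^k}{\varphi(q)\cL},\qquad
\ll\frac{i_0\theta^2x\cL^{k-1}}{\varphi(q)},\qquad
\ll\frac{\theta x\cL^{k-1}}{\varphi(q)}.
\]
Hence $E(f_0;q,a)\ll x\cL^{\eps-1}/\varphi(q)$ for every $q\sim Q$ and every $a$ coprime
to $q$.

The sequences $\beta^{(i)}$ are Siegel--Walfisz with $N=y_i$, uniformly in $i$. This
follows from the hypothesis on $f$, since the condition $(p,r)=1$ removes at most $\tau(r)$
primes. By Corollary \ref{cor:main} and Markov's inequality,
\[
\sum_{i<i_0}\ \max_{\substack{a\in\cA\\(a,q)=1}}|E(\alpha^{(i)}*\beta^{(i)};q,a)|
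\le\frac x{Q\cL}
\]
for all but $O(Q\cL^{-B})$ moduli $q\sim Q$. The corollary follows.

\section{Proof of Theorem \ref{thm:kak}}

Let $\Pi$ be the product of the first $J$ odd primes, where $J$ is maximal subject to
$\Pi\le x^\delta$. By the prime number theorem, $J=(\delta+o(1))\log x/\log\log x$. For
$m\sim M$, set $\alpha_m=1$ if there are integers $n\sim N$ and $0\le r\le4T$ such that
$4mn+r^2$ is a square modulo $\Pi$. Otherwise set $\alpha_m=0$.

For given $n$ and $r$, the proportion of admissible classes $m\bmod\Pi$ is at most
\[
\prod_{p\mid\Pi,\ p\nmid n}\frac{p+1}{2p}\le n\Bigl(\frac23\Bigr)^J.
\]
Since $\log(3/2)>3/10$, it follows that $\sum_m\alpha_m\ll MT^3(2/3)^J=o(M)$.

For a prime $q\sim Q$, choose $1\le a\le\Pi$ with $a\equiv q^2\md\Pi$, as in \cite{GR}.
Then $a<q$, so $(a,q)=1$. Suppose that $m\sim M$, $n\sim N$ and $mn\equiv a\md q$. Then
$mn=a+rq$ with $0\le r\le4T$, and
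\[
4mn+r^2\equiv(2q+r)^2\md\Pi.
\]
So $\alpha_m=1$. For each of the $N$ values of $n$ there are at least
$\lfloor M/q\rfloor\ge M/(4Q)$ such $m$. Therefore
\[
E(\alpha*\beta;q,a)\ge\frac{MN}{4Q}-o\Bigl(\frac{MN}Q\Bigr)\ge\frac x{5Q},
\]
as claimed.

\end{document}
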